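\documentclass[leqno]{amsart}
\title{The Griffiths group of every abelian threefold has infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\Qu}{\breve{\mathbb{Q}}_p}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\Cer}{\mathrm{Cer}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\dR}{\mathrm{dR}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\subjclass[2020]{14C25, 11G10, 14F30}
\keywords{Griffiths group; Ceresa cycle; Serre--Tate coordinates; Hecke orbits}

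\begin{abstract}
We prove that the Griffiths group of codimension two cycles has infinite rank for every abelian threefold over an algebraically closed field of characteristic zero. We also prove that the Chow group of such a threefold is infinite modulo $p$ for a set of primes $p$ of positive density. The theorems of Nori and Totaro on these questions concern very general threefolds, whereas ours apply to each individual one, including all those defined over $\Qb$.
\end{abstract}
\maketitle

\section{Introduction}

The difference between homological and algebraic equivalence on a smooth projective variety $X$ is measured by the Griffiths groups $\Griff^i(X)$. Griffiths (\cite{Gr}) found that they need not vanish, and Clemens (\cite{Cl}) that they can have infinite rank. For abelian varieties the first interesting case is $\Griff^2$ of a threefold. Ceresa (\cite{Ce}) showed that the cycle $C-C^-$ is nontrivial in this group for the Jacobian of a very general curve $C$ of genus three. Nori (\cite{No}) and Bardelli (\cite{Ba}) then proved that $\Griff^2(A)$ has infinite rank for a very general abelian threefold $A$. For the same $A$, the group $\CH^2(A)/p$ was shown to be infinite for almost all primes $p$ by Rosenschon and Srinivas (\cite{RoSr}), and for all $p$ by Totaro (\cite{To}).

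These arguments use the monodromy of the universal family, and they do not apply to a prescribed threefold. There, results have been obtained for particular examples and families. Harris (\cite{Ha}) and Bloch (\cite{Bl}) treated the Jacobian of the Fermat quartic, and Buhler, Schoen and Top (\cite{BST}) studied cubes of elliptic curves. For the cube of the Fermat cubic, Schoen (\cite{Sch}) proved that $\CH^2/p$ is infinite when $p\equiv1\pmod 3$, and Scavia (\cite{Sca}) extended this to all $p>5$. To our knowledge, it was not known even that $\Griff^2(A)\neq0$ for every abelian threefold $A$. We prove the following.

\begin{theorem}\label{main}
Let $A$ be an abelian threefold over an algebraically closed field of characteristic zero.
\begin{itemize}
\item[(1)] The vector space $\Griff^2(A)\otimes\Q$ has infinite dimension.
\item[(2)] The group $\CH^2(A)/p$ is infinite for all $p$ in a set of primes of positive density.
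\end{itemize}
\end{theorem}

Over $\Qb$ the primes can be specified. Call an abelian threefold over $\Qb_p$ \emph{admissible} if it has good reduction and either the reduction is ordinary, or $p$ is odd and the reduction has $p$-rank two.

\begin{theorem}\label{modp}
Let $A$ be an abelian threefold over $\Qb$ and let $p$ be a prime. Suppose that $A$ has good reduction for every embedding $\Qb\hookrightarrow\Qb_p$ and is admissible for at least one. Then $\CH^2(A)/p$ is infinite.
\end{theorem}

For example, if $E$ is any elliptic curve over $\Q$, then $\CH^2(E^3_{\Qb})/p$ is infinite for every good ordinary prime $p$. For the Fermat cubic this is Schoen's theorem. The first part of Theorem \ref{main} also passes to other varieties.

\begin{corollary}\label{dominate}
Let $X$ be a smooth projective complex variety of dimension $n$ with a surjective morphism to an abelian threefold. Then $\Griff^i(X)\otimes\Q$ has infinite dimension for $2\leq i\leq n-1$.
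\end{corollary}

The cycles we use are Nori's, namely the Ceresa cycles of Jacobians isogenous to $A$. We place infinitely many of these Jacobians at the $p$-power roots of unity $\zeta$ of a Serre--Tate disc. The $p$-adic Abel--Jacobi invariants of their cycles are then the values $F(\zeta)$ of one analytic function, whose second logarithmic derivative is bounded. If the Griffiths group had finite rank, these values would lie in a fixed local field, and Galois conjugation would force that derivative to be constant. This is an algebraic condition on the centre of the disc, and we violate it by moving the centre in its Hecke orbit.

Playing Galois conjugation of roots of unity against Zariski density is the method of Sinnott (\cite{Si}) and Hida (\cite{Hi}) for non-vanishing of L-values. The description of $p$-adic Abel--Jacobi invariants by primitives in a Serre--Tate coordinate is modelled on the work of Bertolini, Darmon and Prasanna (\cite{BDP}). The geometric inputs are the infinitesimal invariant computed by Collino and Pirola (\cite{CoPi}) and the density theorems of Chai (\cite{Ch}) and of D'Addezio and van Hoften (\cite{DvH}). The passage to cycles modulo $p$ follows the ideas of Bloch and Esnault (\cite{BlEs}), as used in \cite{Sch} and \cite{To}. We prove nothing modulo primes at which the reduction is bad or has $p$-rank at most one, and nothing for simple abelian varieties of higher dimension.

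\tableofcontents

\section{Algebraic cycles}

\subsection{Chow groups and Griffiths groups}
Let $A$ be an abelian threefold over an algebraically closed field of characteristic zero. We write $\CH^2(A)_0\subset\CH^2(A)$ for the subgroup of homologically trivial classes. The quotient is torsion free, so $\CH^2(A)_0/p$ injects into $\CH^2(A)/p$. The group $\Griff^2(A)$ is the quotient of $\CH^2(A)_0$ by algebraic equivalence. It does not change under extension of algebraically closed fields.

An isogeny $\phi:A\to A'$ of principally polarized abelian varieties has \emph{multiplier} $n$ if it pulls the polarization of $A'$ back to $n$ times that of $A$. Its transpose $A'\to A$ then also has multiplier $n$. For a curve $C$ in its Jacobian $J(C)$, put $C^-=[-1]_*C$. The class of $C-C^-$ in the Griffiths group does not change when either curve is translated. If $A$ is principally polarized, we let
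\[
\Cer(A)\subset\Griff^2(A)
\]
be the subgroup generated by the classes $\phi_*(C-C^-)$, where $C$ is a smooth plane quartic and $\phi:J(C)\to A$ is an isogeny having a multiplier.

\subsection{The $p$-adic Abel--Jacobi map}\label{sec:aj}
Let $L/\Q_p$ be a finite extension, and let $A/L$ be an abelian threefold with good reduction. Put $V=H^3(A_{\Qb_p},\Q_p(2))$. A homologically trivial cycle $z$ of codimension two defined over $L$ gives an extension of Galois representations
\[
0\longrightarrow V\longrightarrow E_z\longrightarrow\Q_p\longrightarrow0
\]
inside the cohomology of the complement of its support (\cite{Ja} Section 9). This extension is crystalline (\cite{Ni}, \cite{Ne}).

Frobenius has weight $-1$ on $D_{\mathrm{cris}}(V)$, so $1$ has a unique Frobenius-fixed lift $s_\varphi\in D_{\mathrm{cris}}(E_z)$. Choose also a lift $s_H\in\Fil^0D_{\dR}(E_z)$. Then
\[
\log(z):=s_H-s_\varphi\in D_{\dR}(V)/\Fil^0=H^3_{\dR}(A/L)/\Fil^2
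\]
is, up to sign, the Bloch--Kato logarithm of $E_z$ (\cite{BlKa} Section 3). For a regular $3$-form $\omega$ we set
\[
\lambda_\omega(z)=\langle\log(z),\omega\rangle,
\]
where $\langle\,,\rangle$ is the Poincar\'e pairing. Letting $L$ grow, we obtain a homomorphism $\lambda_\omega:\CH^2(A_{\Qb_p})_0\to\Qb_p$. We extend the definition linearly to forms with coefficients in $\C_p$. It has the following properties:
\begin{itemize}
\item[(A1)] $\lambda_\omega(\sigma z)=\sigma\lambda_\omega(z)$ for $\sigma\in\mathrm{Gal}(\Qb_p/L)$, if $\omega$ is defined over $L$;
\item[(A2)] $\lambda_\omega(\phi_*z)=\lambda_{\phi^*\omega}(z)$ for an isogeny $\phi$;
\item[(A3)] $\lambda_\omega$ factors through $\Griff^2(A_{\Qb_p})$.
\end{itemize}
The first two express functoriality. For the third, an algebraically trivial class is the image of a divisor of degree zero on a curve $Y$ under a correspondence. Its logarithm therefore comes from $H^1_{\dR}(Y)$. The correspondence maps this space into $\Fil^1H^3_{\dR}(A)$, which is orthogonal to $\omega$.

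\section{Moduli of abelian threefolds}

\subsection{Hecke correspondences and the Torelli map}\label{sec:moduli}
Fix a prime $p$ and an integer $N\geq3$ prime to $p$. Let $\mathcal{A}$ be the moduli scheme over $\Z_p$ of principally polarized abelian threefolds with full level $N$ structure. Let $\mathcal{H}$ be the first de Rham cohomology bundle of the universal family. It carries the Gauss--Manin connection $\nabla$, an alternating form $\langle\,,\rangle$, and the Lagrangian subbundle $\Fil^1$. The Kodaira--Spencer map identifies tangent vectors of $\mathcal{A}$ with symmetric homomorphisms $\Fil^1\to\mathcal{H}/\Fil^1$.

For $n$ prime to $p$, let $T_n$ classify isogenies $A\to A'$ of multiplier $n$, with unrelated level structures on $A$ and $A'$. Both projections $T_n\to\mathcal{A}$ are finite \'etale.

A principally polarized abelian threefold over an algebraically closed field is the Jacobian of a smooth plane quartic, the Jacobian of a smooth hyperelliptic curve, or a polarized product (\cite{OoUe}). For a quartic $C$ the map $\mathrm{Sym}^2H^0(\Omega_C)\to H^0(\Omega_C^{\otimes2})$ is bijective, so the Torelli map is \'etale at $C$. We can therefore fix an affine scheme $\mathcal{M}$, \'etale over $\mathcal{A}$, with the following properties:
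\begin{itemize}
\item[(M1)] the image of $\mathcal{M}$ contains every point of $\mathcal{A}(\bar\F_p)$ which is the Jacobian of a smooth quartic;
\item[(M2)] the universal abelian scheme over $\mathcal{M}$ is the Jacobian $\mathcal{J}$ of a family $\mathcal{C}$ of smooth quartics;
\item[(M3)] there are sections $e$ of $\mathcal{C}$ and $b$ of $\mathcal{J}$ such that the embeddings $Q\mapsto[Q-e]$ and $Q\mapsto b-[Q-e]$ have disjoint images $\mathcal{C}_+$ and $\mathcal{C}_-$.
\end{itemize}
The last condition says that $b$ avoids a theta divisor, which can be arranged \'etale locally.

\subsection{Serre--Tate discs and isogenies}\label{sec:st}
Let $\Qu\subset\C_p$ be the completion of the maximal unramified extension of $\Q_p$. Let $K$ be a finite extension of $\Qu$ with ring of integers $O$, and put
\[
\Lambda=O[[t-1]],\qquad\theta=t\frac{d}{dt}.
\]
We write $\mathbb{D}$ for the contravariant Dieudonn\'e crystal. It is exact on $p$-divisible groups, and for an abelian scheme it recovers the first de Rham cohomology with its connection and filtration (\cite{BBM}).

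Let $A$ be a principally polarized abelian threefold over $O$. If its reduction has positive $p$-rank, there is a closed immersion $\iota:\mu_{p^\infty}\hookrightarrow A[p^\infty]$. By duality $\iota$ gives a surjection $A[p^\infty]\to\Q_p/\Z_p$. The image of $\mathbb{D}(\Q_p/\Z_p)$ spans a line
\[
l(\iota)\subset H^1_{\dR}(A_K),
\]
which is not contained in $\Fil^1$. If $\phi:A\to A'$ has multiplier prime to $p$, then $\phi^*l(\phi\circ\iota)=l(\iota)$.

\begin{proposition}\label{disc}
Given $(A,\iota)$, there are a principally polarized abelian scheme $B$ over $\Lambda$, whose fibre at $t=1$ is $A$, and a basis $\eta_1,\eta_2,\eta_3$ of its invariant differentials, with the following properties.
\begin{itemize}
\item[(1)] The classes $\eta_2$, $\eta_3$ and $\nabla_\theta\eta_1$ are horizontal, and $\nabla_\theta\eta_1$ spans $l(\iota)$ at $t=1$.
\item[(2)] For each $\zeta\in\mu_{p^n}$ there is an isogeny $\phi_\zeta:B_\zeta\to A$ of multiplier $p^{2n}$ with $\phi_\zeta^*\eta_i(1)=p^n\eta_i(\zeta)$ for all $i$.
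\end{itemize}
\end{proposition}

\begin{proof}
Let
\[
0\longrightarrow\mu_{p^\infty}\stackrel{j}{\longrightarrow}\mathcal{K}_t\longrightarrow\Q_p/\Z_p\longrightarrow0
\]
be the $p$-divisible group over $\Lambda$ of the deformation of an ordinary elliptic curve with Serre--Tate parameter $t$. Let $\beta$ be the invariant differential on $\mathcal{K}_t$ with $j^*\beta=dT/T$. By \cite{Ka} Sections 3 and 4, the class $\alpha=\nabla_\theta\beta$ is a horizontal generator of $\mathbb{D}(\Q_p/\Z_p)\subset\mathbb{D}(\mathcal{K}_t)$.

Put $G=A[p^\infty]$. The product $G\times\mathcal{K}_t$ is principally polarized, and the image $M$ of $(\iota,-j)$ is isotropic. Hence $G_t=M^\perp/M$ is a principally polarized $p$-divisible group over $\Lambda$. At $t=1$ the group $\mathcal{K}_t$ splits, which identifies $G_1$ with $G$. The Serre--Tate theorem (\cite{Ka} Section 1) and Grothendieck's existence theorem give $B$ with $B[p^\infty]=G_t$.

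Choose a basis $\eta_i^0$ of the invariant differentials on $A$ such that $\iota^*\eta_1^0=dT/T$ and $\iota^*\eta_2^0=\iota^*\eta_3^0=0$. The elements
\[
(\eta_1^0,\beta),\qquad(\eta_2^0,0),\qquad(\eta_3^0,0)
\]
of $\Fil^1\mathbb{D}(G\times\mathcal{K}_t)$ vanish on $M$. They thus define differentials $\eta_1,\eta_2,\eta_3$ on $G_t$. These form a basis, because they do so at $t=1$. Since $G$ is constant over $\Lambda$, the last two are horizontal, and $\nabla_\theta\eta_1$ is the class of $(0,\alpha)$. On $M^\perp$ the maps to $\Q_p/\Z_p$ coming from the two factors agree up to sign. So at $t=1$ this class spans $l(\iota)$, which proves (1).

The extension class of $\mathcal{K}_\zeta$ is killed by $p^n$. There is therefore a homomorphism $\psi:\mathcal{K}_\zeta\to\mathcal{K}_1$ inducing $p^n$ on both $\mu_{p^\infty}$ and $\Q_p/\Z_p$. Over $\bar\F_p$ it is multiplication by $p^n$. The map $p^n\times\psi$ induces a homomorphism $G_\zeta\to G$, whose reduction is again multiplication by $p^n$. By the Serre--Tate theorem it comes from an isogeny $\phi_\zeta$. The multiplier can be read off from the reduction, and the formula for $\phi_\zeta^*\eta_i(1)$ follows from $\psi^*\beta=p^n\beta$.
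\end{proof}

\subsection{A differential operator}\label{sec:diffop}
The derivation $\theta$ is induced by an algebraic vector field. For a vector $a$ in a fibre of $\mathcal{H}$, put $N_a(\eta)=\langle a,\eta\rangle a$, and extend $N_a$ to $\wedge^3\mathcal{H}$ as a derivation. We have $N_a^2=0$ on both spaces. Let $\xi(a)$ be the tangent vector whose Kodaira--Spencer class is induced by $N_a$.

Let $P$ be the total space of the bundle $\mathcal{H}\oplus\wedge^3\Fil^1$ over $\mathcal{M}_{\Q_p}$, with points $(x,a,\omega)$. For any local section $\omega$ of $\wedge^3\Fil^1$ we have $\nabla_{\xi(a)}\omega\equiv N_a\omega$ modulo $\wedge^3\Fil^1$. Hence there is a unique algebraic vector field $\Theta$ on $P$, lying over $\xi(a)$, for which the tautological sections satisfy
\begin{equation}\label{flow}
\nabla_\Theta a=0,\qquad\nabla_\Theta\omega=N_a\omega.
\end{equation}
In particular $\nabla_\Theta^2\omega=0$.

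Suppose that the threefold of Proposition \ref{disc} is $\mathcal{J}_x$ for some $x\in\mathcal{M}(O)$. As $\mathcal{M}$ is \'etale over $\mathcal{A}$, the family $B$ defines a point $x_t\in\mathcal{M}(\Lambda)$. Put $a'=\nabla_\theta\eta_1$. Differentiating $\langle\eta_1,\eta_i\rangle=0$ gives $\langle a',\eta_2\rangle=\langle a',\eta_3\rangle=0$. The function $c=\langle a',\eta_1\rangle$ has derivative zero, and it is nonzero because $a'\notin\Fil^1$. After enlarging $K$ we can set
\[
a_t=c^{-1/2}a',\qquad\omega_t=\eta_1\wedge\eta_2\wedge\eta_3.
\]
Then $\nabla_\theta\eta_i=N_{a_t}\eta_i$ for each $i$. Consequently the morphism
\begin{equation}\label{curve}
\gamma=(x_t,a_t,\omega_t):\mathrm{Spec}\,\Lambda[1/p]\longrightarrow P
\end{equation}
satisfies $\theta\circ\gamma^*=\gamma^*\circ\Theta$ on functions.

\section{The Ceresa cycle and the Collino--Pirola formula}\label{sec:cp}

Let $\mathcal{U}=\mathcal{J}\setminus(\mathcal{C}_+\sqcup\mathcal{C}_-)$. Blowing up the two curves exhibits $\mathcal{U}$ as the complement of a smooth relative divisor in a smooth projective scheme over $\mathcal{M}$. Let $\mathcal{E}$ be its third relative de Rham cohomology bundle over $\mathcal{M}_{\Q_p}$. The two curves have the same nonzero cohomology class, so the Gysin sequence gives an extension of filtered bundles with connection
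\begin{equation}\label{gysin}
0\longrightarrow\wedge^3\mathcal{H}\longrightarrow\mathcal{E}\longrightarrow\mathcal{O}\longrightarrow0.
\end{equation}
The section $1$ of the quotient corresponds to $\mathcal{C}_+-\mathcal{C}_-$ and has filtration degree two. Since $\mathcal{M}$ is affine, we can fix an algebraic lift $s_H\in\Fil^2\mathcal{E}$ of $1$. By Griffiths transversality, $\nabla s_H$ takes values in $\Fil^1(\wedge^3\mathcal{H})$.

We use the crystalline comparison theorem for the complement of a relative normal crossings divisor (\cite{Fa}; see also \cite{Ya} for the fibres and \cite{Sh} for the isocrystal). It says that the local system formed by the groups $H^3(\mathcal{U}_{y,\Qb_p},\Q_p)$ is crystalline, and is associated with the filtered convergent $F$-isocrystal $\mathcal{E}$. In particular, on the residue disc of a point $\bar x$ of $\mathcal{M}$ over a finite field, the horizontal sections of $\mathcal{E}$ form the logarithmic crystalline cohomology of $\mathcal{U}_{\bar x}$. Evaluation at a point $y$ of the disc identifies this space, compatibly with Frobenius, with $D_{\mathrm{cris}}$ of the fibre at $y$. Splitting it by Frobenius weights gives the following.

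\begin{fact}\label{cris}
On each residue disc of $\mathcal{M}$ there is a horizontal rigid analytic lift $s_\varphi\in\mathcal{E}$ of $1$ such that
\[
\lambda_\omega(\mathcal{C}_{+,y}-\mathcal{C}_{-,y})=\langle s_H(y)-s_\varphi(y),\omega\rangle
\]
for every $\Qb_p$-point $y$ of the disc and every $3$-form $\omega$ on $\mathcal{J}_y$.
\end{fact}

The section $s_\varphi$ need not be algebraic or bounded, but two differentiations remove it. Define a regular function on $P$ by
\[
f(x,a,\omega)=\langle\nabla_{\xi(a)}s_H,\,N_a\omega\rangle.
\]

\begin{lemma}\label{ode}
Let $s_0$ be a horizontal lift of $1$ on a complex or rigid analytic open subset of $\mathcal{M}$. Over that subset,
\[
\Theta^2\langle s_H-s_0,\omega\rangle=f.
\]
\end{lemma}

\begin{proof}
The space $\Fil^1(\wedge^3\mathcal{H})$ is orthogonal to $\omega$. So (\ref{flow}) gives $\Theta\langle s_H-s_0,\omega\rangle=\langle s_H-s_0,N_a\omega\rangle$. Differentiate again, and use that $s_0$ and $N_a\omega$ are killed by $\nabla_\Theta$.
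\end{proof}

Fix an embedding $\Q_p\hookrightarrow\C$. If $s_0$ is an integral Betti class, then $s_H-s_0$ represents the normal function of the Ceresa cycle. Thus $f$ is the value of its Griffiths infinitesimal invariant on $\xi(a)\otimes N_a\omega$. This value was computed in \cite{CoPi}.

\begin{theorem}[Collino--Pirola]\label{cp}
Let $(x,a,\omega)\in P(\C)$ with $a\notin\Fil^1$ and $\omega\neq0$. If the pencil $W=a^\perp\cap H^0(\mathcal{C}_x,\Omega^1)$ has no base point, then $f(x,a,\omega)\neq0$.
\end{theorem}

We recall how this arises from their formula. Write $C=\mathcal{C}_x$. The vector $\xi(a)$ is the class of a non-split extension
\[
0\to\mathcal{O}_C\to\mathcal{F}\to\Omega_C\to0.
\]
A basis of $W$ lifts to sections of $\mathcal{F}$. The exterior product of the lifts is a differential $\rho$ on $C$, the adjoint form, and changing the lifts changes $\rho$ by an arbitrary element of $W$. Collino and Pirola show that $f(x,a,\omega)$ is a nonzero multiple of $\langle a,\rho\rangle$. If this were zero, then $\rho\in W$, so we could choose lifts with product zero. They would generate a line bundle mapping isomorphically to $\Omega_C$, and the extension would split.

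We need one further derivative.

\begin{corollary}\label{third}
The function $\Theta f$ does not vanish identically on any component of $P$.
\end{corollary}

\begin{proof}
We work near a complex point $x$. The period map identifies a neighbourhood of $x$ with an open subset of the Lagrangian Grassmannian of $\mathcal{H}_x$. So $\Phi(\omega)=\langle s_H-s_0,\omega\rangle$ is a function on an open subset of the Pl\"ucker cone, homogeneous of degree one. By (\ref{flow}), the flow of $\Theta$ for time $s$ takes $\omega$ to $\omega+sN_a\omega$. Write
\[
g(s)=\Phi(\omega+sN_a\omega)=\sum_{k\geq0}g_ks^k.
\]
Lemma \ref{ode} gives $f=2g_2$ and $\Theta f=6g_3$ at $(x,a,\omega)$.

Let $\eta\in\Fil^1$ and $c=\langle a,\eta\rangle$. On $\Fil^1$, the difference $N_{a+\eta}-N_a$ is the endomorphism $\langle a,\cdot\rangle\eta$, which has trace $c$. Therefore $N_{a+\eta}\omega=N_a\omega+c\omega$. Replacing $a$ by $a+\eta$ replaces $g(s)$ by $(1+cs)g(s/(1+cs))$, whose cubic coefficient is $g_3-cg_2$. Hence
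\[
\Theta f(x,a+\eta,\omega)=\Theta f(x,a,\omega)-3\langle a,\eta\rangle f(x,a,\omega).
\]
A general pencil of lines has no base point on a plane quartic. By Theorem \ref{cp}, the last term is nonzero for general $a$, $\eta$ and $\omega$.
\end{proof}

\section{Zariski density of Hecke orbits}\label{sec:density}

We now look for a point in a given Hecke orbit whose reduction is the Jacobian of a smooth quartic and at which $\Theta f\neq0$. The first condition concerns the special fibre of $\mathcal{A}$, and the second its generic fibre.

For $r=2,3$, let $V_r\subset\mathcal{A}_{\bar\F_p}$ be the locus of $p$-rank $r$. The locus $V_3$ is open and dense, and $V_2$ is a nonempty open subset of the divisor of the Hasse invariant. Thus $\dim V_r=r+3$. Each $V_r$ is a central leaf, which means that the polarized $p$-divisible groups of its geometric points form a single isomorphism class.

\begin{theorem}[\cite{Ch} for $r=3$; \cite{DvH} for $r=2$]\label{hecke}
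Suppose that $r=3$, or that $r=2$ and $p$ is odd. For every $\bar x\in V_r(\bar\F_p)$, the union of the sets $T_n(\bar x)$ with $p\nmid n$ is Zariski dense in $V_r$.
\end{theorem}

Let $S_r\subset V_r$ be the locus of points which are not Jacobians of smooth quartics. Then
\begin{equation}\label{dim}
\dim S_r\leq r+2
\end{equation}
in the cases of Theorem \ref{hecke}. Indeed, polarized products form a locus of dimension four, and hyperelliptic Jacobians a locus of dimension five. For odd $p$, the non-ordinary hyperelliptic Jacobians form a locus of dimension four (\cite{GlPr}).

In characteristic zero, let $Y$ be the complement of $\Fil^1$ in the total space of $\mathcal{H}$ over $\mathcal{A}_{\Q_p}$.

\begin{lemma}\label{finite}
Let $Z\subset Y$ be closed, nowhere dense, and stable under scaling. There is a finite set $I$ of integers prime to $p$ with the following property. For every geometric point $(A,a)$ of $Y$, there are $n\in I$ and a point $\phi:A\to A'$ of $T_n$ such that $(A',(\phi^*)^{-1}a)\notin Z$.
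\end{lemma}

\begin{proof}
Let $U_n\subset Y$ be the set of points for which such a $\phi$ exists in $T_n$. It is open because $T_n$ is \'etale over $\mathcal{A}$. Since $Y$ is noetherian, it suffices to show that the $U_n$ with $p\nmid n$ cover $Y(\C)$.

Let $(A,a)\in Y(\C)$, and put $H=H^1(A,\Z)$ and $L=\Fil^1H_\C$. Near $(A,a)$, we identify $Y$ with the manifold of pairs consisting of a Lagrangian subspace of $H_\C$ and a vector outside it. The group $\mathrm{Sp}(H_\C)$ acts transitively on that manifold.

Let $h$ be a nonzero holomorphic germ at $(L,a)$ which vanishes on $Z$. By transitivity, $g\mapsto h(gL,ga)$ is a nonzero germ at the identity of $\mathrm{Sp}(H_\C)$. It cannot vanish identically on $\mathrm{Sp}(H_{\mathbb{R}})$, and hence cannot do so on the dense subgroup $\mathrm{Sp}(H\otimes\Z_{(p)})$. Choose $g$ in this subgroup, near the identity, with $h(gL,ga)\neq0$.

The pair $(gL,ga)$ is a point $(A',a')\notin Z$. For some integer $m$ prime to $p$, the map $mg^{-1}$ is $\phi^*$ for an isogeny $\phi:A\to A'$ of multiplier $m^2$. As $\phi^*a'=ma$ and $Z$ is stable under scaling, we have $(A,a)\in U_{m^2}$.
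\end{proof}

\begin{proposition}\label{good}
Let $(A,\iota)$ be as in Section \ref{sec:st}. Suppose that the reduction of $A$ has $p$-rank $r$, with $r$ and $p$ as in Theorem \ref{hecke}. After enlarging $K$, there are $x\in\mathcal{M}(O)$ and an isogeny $\phi:A\to\mathcal{J}_x$ of multiplier prime to $p$ such that
\[
\Theta f(x,a,\omega)\neq0
\]
for all nonzero $a\in l(\phi\circ\iota)$ and all nonzero $\omega$.
\end{proposition}

\begin{proof}
The function $\Theta f$ is linear in $\omega$ and homogeneous in $a$. Consider the pairs $(x,a)$ with $a\notin\Fil^1$ at which it vanishes for all $\omega$. Let $Z$ be the Zariski closure of their image in $Y$. It is stable under scaling, and it is nowhere dense by Corollary \ref{third}. Let $I$ be given by Lemma \ref{finite}.

Let $S\subset V_r$ consist of the points $\bar y$ such that $T_n(\bar y)$ meets $S_r$ for some $n\in I$. By (\ref{dim}), we have $\dim S<\dim V_r$. Theorem \ref{hecke} gives a point outside $S$ in the Hecke orbit of the reduction of $A$. The corresponding isogeny lifts over $O$ to an isogeny $\phi':A\to A'$ of multiplier prime to $p$.

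Apply Lemma \ref{finite} to $A'$ and a generator of $l(\phi'\circ\iota)$. We obtain an isogeny $\phi'':A'\to A''$ with multiplier in $I$. Put $\phi=\phi''\circ\phi'$. Then $(A'',a)\notin Z$ for nonzero $a\in l(\phi\circ\iota)$. By the definition of $S$, the reduction of $A''$ is the Jacobian of a smooth quartic. By (M1) and Hensel's lemma, $A''=\mathcal{J}_x$ for some $x\in\mathcal{M}(O)$. This $x$ has the required property.
\end{proof}

\section{Non-vanishing in the Griffiths group}

We begin with the lemma on Galois conjugation.

\begin{lemma}\label{measure}
Let $K$ be a finite extension of $\Qu$, and let $F\in K[[t-1]]$ converge on the open unit disc. Suppose that $\theta^2F$ has bounded coefficients, and that the values $F(\zeta)$, for $\zeta\in\mu_{p^\infty}$, all lie in one finite extension of $K$. Then $\theta^2F$ is constant.
\end{lemma}

\begin{proof}
We may assume that the values lie in $K$. The image of the cyclotomic character of $K$ contains $1+p^m\Z_p$ for some $m\geq1$. Conjugating $F(\zeta)$ therefore gives
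\[
F(\zeta^u)=F(\zeta)\qquad(u\in1+p^m\Z_p,\ \zeta\in\mu_{p^\infty}).
\]
By Amice's theorem, $F(t)=\int_{\Z_p}t^y\,d\mu(y)$ for a locally analytic distribution $\mu$. Finite Fourier inversion shows that the values of $\mu$ on balls are invariant under multiplication by $1+p^m\Z_p$.

The distribution $y^2\mu$ corresponds to $\theta^2F$, so it is a bounded measure. Hence $\mu$ is a bounded measure on each set $p^j\Z_p^\times$. Let $b\in p^j\Z_p^\times$ and $n\geq j+m$. For every $k$, the ball $b+p^n\Z_p$ is a union of $p^k$ cosets of $p^{n+k}\Z_p$. The group $1+p^{n-j}\Z_p$ permutes these cosets transitively, so
\[
\mu(b+p^n\Z_p)=p^k\mu(b+p^{n+k}\Z_p).
\]
The right side tends to zero as $k$ grows. Thus $\mu$ vanishes on every $p^j\Z_p^\times$. The bounded measure $y^2\mu$ is therefore supported at $0$. It is a multiple of the Dirac measure, so $\theta^2F$ is constant.
\end{proof}

Both parts of Theorem \ref{main} rest on the following local statement.

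\begin{theorem}\label{local}
Let $A$ be an admissible principally polarized abelian threefold over $\Qb_p$, and let $\omega$ be a nonzero regular $3$-form on it. Then $\lambda_\omega(\Cer(A))$ is not contained in any finite extension of $\Qu$.
\end{theorem}

\begin{proof}
Choose a model of $A$ over the ring $O$ of Section \ref{sec:st}, and choose $\iota$. Let $\phi:A\to\mathcal{J}_x$ be as in Proposition \ref{good}, and let $\psi:\mathcal{J}_x\to A$ be its transpose. Apply Proposition \ref{disc} to $(\mathcal{J}_x,\phi\circ\iota)$, and form the morphism $\gamma=(x_t,a_t,\omega_t)$ of (\ref{curve}).

The open unit disc is mapped by $x_t$ into one residue disc of $\mathcal{M}$. With $s_\varphi$ as in Fact \ref{cris}, put
\[
F(t)=\langle s_H(x_t)-s_\varphi(x_t),\omega_t\rangle.
\]
This is a rigid analytic function over $K$ on the open unit disc. By Lemma \ref{ode},
\[
\theta^2F=\gamma^*f\in\Lambda[1/p],
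\]
so $\theta^2F$ has bounded coefficients. It is not constant, since
\[
\theta^3F(1)=\Theta f(x,a_1,\omega_1)\neq0.
\]
By Lemma \ref{measure}, the values $F(\zeta)$ do not lie in a finite extension of $K$.

Let $\zeta\in\mu_{p^n}$. The threefold $B_\zeta=\mathcal{J}_{x_\zeta}$ is isogenous to $A$. It is therefore defined over $\Qb_p$, together with its polarization, its level structure and the isogeny. As $\mathcal{M}$ is \'etale over $\mathcal{A}$, the point $x_\zeta$ is also defined over $\Qb_p$. So we have a class
\[
z_\zeta=(\psi\circ\phi_\zeta)_*(\mathcal{C}_{+,x_\zeta}-\mathcal{C}_{-,x_\zeta})\in\Cer(A).
\]
Write $\psi^*\omega=c\,\omega_1$, where $c\neq0$ is algebraic over $K$. By (A2), Proposition \ref{disc}(2) and Fact \ref{cris},
\[
\lambda_\omega(z_\zeta)=c\,p^{3n}F(\zeta).
\]
The theorem follows.
\end{proof}

Admissible primes are supplied by an argument of Ogus (\cite{Og} Section 2).

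\begin{lemma}\label{ogus}
Let $p\neq31$, and let $A$ be an abelian threefold over $\F_p$ all of whose $31$-torsion points are rational. Then $p$ is odd and $A$ has $p$-rank at least two.
\end{lemma}

\begin{proof}
The Weil pairing gives $p\equiv1\pmod{31}$. Let $\alpha_1,\ldots,\alpha_6$ be the eigenvalues of Frobenius, and put $b=\sum_{i<j}\alpha_i\alpha_j\in\Z$. Then $|b|\leq15p$ and $b\equiv15\pmod{31}$.

Suppose that the $p$-rank is at most one. At a given place above $p$, at most one $\alpha_i$ is a unit, so $p$ divides $b$. The integer $b/p$ has absolute value at most $15$ and is congruent to $15$ modulo $31$. Hence $b=15p$, and $\alpha_i\alpha_j=p$ for all $i<j$. The $\alpha_i$ are then all equal to one square root of $p$. This is impossible, since their sum is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
The space $\Griff^2(A)\otimes\Q$ is invariant under isogeny, so we may assume that $A$ is principally polarized. Spread $A$ out to a principally polarized abelian scheme, with full level $31$ structure, over a finitely generated subring $R$ of the ground field containing $1/31$. By Cassels' embedding theorem (\cite{Ca}), the ring $R$ embeds in $\Z_p$ for some prime $p$. The resulting threefold $A_{\Qb_p}$ is admissible by Lemma \ref{ogus}.

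The Griffiths groups of $A$ and $A_{\Qb_p}$ are isomorphic, since both agree with the one over an algebraic closure of the fraction field of $R$. Suppose that their rank is finite. By (A3), the image of $\lambda_\omega$ spans a finite-dimensional $\Q$-subspace of $\Qb_p$. It therefore lies in a finite extension of $\Q_p$, contrary to Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dominate}]
Let $\pi:X\to A$ be the given morphism and let $h$ be an ample class. The projection formula gives $\pi_*(h^{n-3}\cdot\pi^*z)=dz$ with $d>0$. Hence $z\mapsto h^{i-2}\cdot\pi^*z$ embeds $\Griff^2(A)\otimes\Q$ in $\Griff^i(X)\otimes\Q$ for $2\leq i\leq n-1$.
\end{proof}

\section{Chow groups modulo $p$}

Let $A$ and $p$ be as in Theorem \ref{modp}, and choose a model of $A$ over a number field $k\subset\Qb\subset\C$. Fix an embedding $v:\Qb\hookrightarrow\Qb_p$ for which $A$ is admissible, and a nonzero $3$-form $\omega$ over $k$. Through $v$ we regard $\lambda_\omega$ as a function on $\CH^2(A)_0$. We will show that it kills infinitely $p$-divisible classes.

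Let $T=H^3(A,\Z_p(2))$. Let $N_n\subset T/p^n$ be the subgroup of classes which vanish at the generic point of $A$, and put
\[
N_\infty=\varprojlim N_n\subset T,\qquad W=N_\infty\otimes\Q_p(-2)\subset H^3(A,\Q_p).
\]
These are stable under $\mathrm{Gal}(\Qb/k)$. The next lemma is a form of the theorem of Bloch and Esnault (\cite{BlEs}); for related results without ordinarity see \cite{FKW}.

\begin{lemma}\label{coniveau}
At the place $v$, we have $D_{\dR}(W)\subset\Fil^1H^3_{\dR}(A)$.
\end{lemma}

\begin{proof}
For an embedding $u:\Qb\hookrightarrow\Qb_p$, let $h^i(u)$ be the dimension of $\mathrm{gr}^iD_{\dR}(W)$ at $u$. We must prove that $h^0(v)=0$.

We first show that $h^3(u)=0$ for every $u$. Let $\mathcal{L}$ be the function field of $A\otimes_u\Qb_p$. Let $\mathcal{R}\subset\mathcal{L}$ be the local ring of the smooth model at the generic point of its special fibre, and let $\Omega^i_{\mathcal{R}}$ denote relative differentials. Every element of $\mathcal{L}^\times$ is a constant times a unit of $\mathcal{R}$. So $\mathrm{dlog}$ maps the Milnor group $K_i^M(\mathcal{L})$ into $\Omega^i_{\mathcal{R}}$. With the norm residue isomorphism (\cite{Vo}), we obtain maps
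\[
H^i(A,\Z/p^n(i))\longrightarrow H^i(\mathcal{L},\Z/p^n(i))=K_i^M(\mathcal{L})/p^n\longrightarrow\Omega^i_{\mathcal{R}}/p^n,
\]
compatible with products.

For $i=1$ this map is, up to sign, the reduction modulo $p^n$ of the Hodge--Tate map (\cite{Ta}, \cite{Co}). Since $H^3=\wedge^3H^1$, the map for $i=3$ is up to sign the reduction of the Hodge--Tate projection
\[
H^3(A,\Z_p(3))\longrightarrow H^0(A,\Omega^3)\otimes_u\C_p.
\]
By construction it kills $N_n(1)$ for every $n$. Hence the projection kills $W(3)$, and $h^3(u)=0$.

The Mumford--Tate conjecture holds for abelian varieties of dimension at most three (see \cite{Mo} for the simple ones and \cite{Com} for products). So $W$ is stable under the Mumford--Tate group of $A$. Let $\mu$ be the Hodge cocharacter, which acts with weight $i$ on $H^{i,3-i}$. Extend $u$ to an isomorphism $\tilde u:\C\to\Qb_p$. By Blasius' theorem (\cite{Bla}), the $p$-adic comparison isomorphism respects Hodge tensors. It follows that $h^i(u)$ is the dimension of the subspace of weight $i$ for $\tilde u(\mu)$ in $W\otimes\Qb_p$.

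Let $c$ denote complex conjugation. Replacing $\tilde u$ by $\tilde u\circ c$ replaces $\mu$ by $\bar\mu$, which interchanges the weights $i$ and $3-i$. Therefore $h^0(v)=h^3(v\circ c)=0$.
\end{proof}

\begin{lemma}\label{divisible}
If $z\in\CH^2(A)_0$ lies in $p^n\CH^2(A)$ for every $n$, then $\lambda_\omega(z)=0$.
\end{lemma}

\begin{proof}
Represent $z$ by a cycle over a number field $L\supset k$. Its Abel--Jacobi class in $H^1(L,T/p^n)$ is the class of the cocycle $\sigma\mapsto\sigma\alpha-\alpha$, where $\alpha\in H^3(A\setminus|z|,\Z/p^n(2))$ is any element with residue $z$.

Write $z=p^nw$ in $\CH^2(A)$. There is a divisor $D\subset A$ which contains the supports of $z$ and $w$, and on which $z-p^nw$ is rationally equivalent to zero. Thus $z$ has class zero in $H^4_D(A,\Z/p^n(2))$, and the restriction of $\alpha$ to $A\setminus D$ extends to $A$. Subtracting such an extension, we may assume that $\alpha$ vanishes at the generic point. The cocycle then takes values in $N_n$.

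The groups $(T/p^n)/N_n$ are finite, so passage to the limit shows that the Abel--Jacobi class vanishes in $H^1(L,T/N_\infty)$. Hence the extension $E_z/W(2)$ splits at $v$. By the uniqueness of the Frobenius-fixed lift, $\log(z)$ lies in the image of $D_{\dR}(W)$. This space is orthogonal to $\omega$ by Lemma \ref{coniveau}.
\end{proof}

\begin{proposition}\label{subgroup}
Let $\pi:A'\to A$ be an isogeny with $A'$ principally polarized. Let $M\subset\CH^2(A)_0$ be a subgroup whose image in $\Griff^2(A)$ contains $\pi_*\Cer(A')$. Then $M/pM$ is infinite.
\end{proposition}

\begin{proof}
Suppose that $z_1,\ldots,z_m$ generate $M/pM$. Then they generate $M/p^nM$ for every $n$. Let $L\supset k$ be a number field over which they are all defined. For $z\in M$ and $\sigma\in\mathrm{Gal}(\Qb/L)$, the class $\sigma z-z$ lies in $p^n\CH^2(A)$ for every $n$. By Lemma \ref{divisible}, we have $\lambda_\omega(\sigma z)=\lambda_\omega(z)$.

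Taking $\sigma$ in the decomposition group at $v$ and using (A1), we find that $\lambda_\omega(M)\subset L_v$. By (A2) and (A3), it follows that $\lambda_{\pi^*\omega}(\Cer(A'))\subset L_v$. The group $\Cer(A')$ is the same over $\Qb$ and over $\Qb_p$, since the Jacobians isogenous to $A'$ and their curves are defined over $\Qb$. This contradicts Theorem \ref{local}.
\end{proof}

Taking $M=\CH^2(A)_0$ proves Theorem \ref{modp}. The freedom in the choice of $M$ allows us to leave $\Qb$.

\begin{proposition}\label{specialize}
Let $\mathcal{B}$ be an abelian scheme of relative dimension three over a smooth connected $\Qb$-variety $S$. Suppose that the fibre $A$ at some $s\in S(\Qb)$ satisfies the hypothesis of Theorem \ref{modp} at $p$. Then $\CH^2(\mathcal{B}_\Omega)/p$ is infinite for every algebraically closed extension $\Omega$ of the function field of $S$.
\end{proposition}

\begin{proof}
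Extension of algebraically closed fields is injective on Chow groups modulo $p$, by specialization. So we may take $\Omega$ to be an algebraic closure of the function field. After passing to an \'etale neighbourhood of $s$, there is an isogeny $\pi:\mathcal{B}'\to\mathcal{B}$ with $\mathcal{B}'$ principally polarized. Let $A'$ be the fibre of $\mathcal{B}'$ at $s$.

Choose a specialization homomorphism $\CH^2(\mathcal{B}_\Omega)\to\CH^2(A)$ (\cite{Fu} Section 20.3). It preserves homological triviality. On classes defined over the corresponding strict henselization of $S$ at $s$, it is restriction to the fibre. Let $M$ be the image of $\CH^2(\mathcal{B}_\Omega)_0$.

An isogeny $J(C)\to A'$ having a multiplier extends over that strict henselization, because Hecke correspondences are \'etale in characteristic zero. The quartic $C$ extends too, because the Torelli map is \'etale at $C$. Thus the image of $M$ in $\Griff^2(A)$ contains $\pi_*\Cer(A')$. By Proposition \ref{subgroup}, the group $M/pM$ is infinite. It is a quotient of $\CH^2(\mathcal{B}_\Omega)_0/p$, which injects into $\CH^2(\mathcal{B}_\Omega)/p$.
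\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Every abelian threefold over an algebraically closed field of characteristic zero has the form $\mathcal{B}_\Omega$. Choose any $s\in S(\Qb)$, and a number field $k$ over which the fibre at $s$ and all its $31$-torsion points are defined. By Lemma \ref{ogus}, this fibre satisfies the hypothesis of Theorem \ref{modp} at all but finitely many primes which split completely in $k$. These primes have positive density, and Proposition \ref{specialize} applies to each of them.
\end{proof}

\end{document}
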